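\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\kpath}{\textsc{$k$-Path}}
\newcommand{\linked}{\textsc{Linked Cycle}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title{Finding paths of length $k^{1-\epsilon}$ in bounded-degree graphs in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\Delta$ and $\epsilon>0$, we give a deterministic polynomial-time algorithm that finds a simple path on at least $k^{1-\epsilon}$ vertices in any undirected graph of maximum degree $\Delta$ that has a simple path on $k$ vertices. The exponents achieved by earlier algorithms were bounded away from 1, even for Hamiltonian cubic graphs. The result nearly matches the $2^{\log^{1-\delta}n}$ hardness of approximation of Karger, Motwani, and Ramkumar. It also shows that, unless $\mathrm{P}=\mathrm{NP}$, the $n^\delta$ hardness that they conjectured fails for graphs of bounded degree. The same guarantee holds for cycles and for paths with prescribed ends.
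\end{abstract}

\section{Introduction}

The \kpath\ problem asks whether a given $n$-vertex graph has a simple path on $k$ vertices. A long line of work has lowered the dependence of the running time on $k$. Among deterministic algorithms, Tsur~\cite{tsur} obtained $O^*(2.554^k)$ and Nederlof~\cite{nederlof} obtained $O^*(2^{k+o(k)})$. For undirected graphs, Ajaykrishnan et al.~\cite{alsx} recently derived a randomized $O^*(2^{o(k)})$ algorithm from a new bound for tensor contraction. The dependence cannot be made polynomial unless $\mathrm{P}=\mathrm{NP}$. This leaves the question of how long a path can be found in polynomial time when a path on $k$ vertices exists.

For directed graphs the answer is negative: the longest path is NP-hard to approximate within $n^{1-\epsilon}$, even for bounded outdegree~\cite{bhk}. For undirected graphs the gap between the known bounds is wide. Table~\ref{tab} lists the algorithms. Karger, Motwani, and Ramkumar~\cite{kmr} proved that for every $\delta>0$, the ratio $2^{\log^{1-\delta}n}$ is impossible unless NP has quasi-polynomial algorithms. This holds for graphs of bounded degree, and even for Hamiltonian cubic graphs~\cite{bst}. They conjectured that the ratio $n^\delta$ is NP-hard for some $\delta>0$. We show that for bounded degree, it is their lower bound that is close to the truth.

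\begin{theorem}\label{thm:main}
For every $\Delta$ and $\epsilon>0$ there is a deterministic polynomial-time algorithm with the following guarantee. Given an undirected graph of maximum degree at most $\Delta$ and two vertices $x,y$ that are joined by a path on $k$ vertices, it finds a path between $x$ and $y$ on at least $k^{1-\epsilon}$ vertices.
\end{theorem}

Trying all pairs $x,y$ gives the same guarantee for the longest path, and trying all edges $xy$ gives it for the longest cycle. In particular, we find a cycle of length $n^{1-\epsilon}$ in every Hamiltonian graph of bounded degree. The earlier polynomial guarantees in Table~\ref{tab} for bounded degree rest on lower bounds for the circumference of 3-connected graphs. Such bounds cannot approach exponent 1, because 3-connected cubic graphs can have circumference $O(n^{0.95})$~\cite{bs}. The exponent in our running time is a very large function of $\Delta$ and $\epsilon$. We do not settle the conjecture of~\cite{kmr} for graphs of unbounded degree.

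\begin{table}
\caption{Lengths of paths that can be found in polynomial time.}
\label{tab}
\centering
\begin{tabular}{lll}
\toprule
Reference & Undirected graphs & Length\\
\midrule
Alon et al.~\cite{ayz} & all & $\Omega(\log k)$\\
Bj\"orklund and Husfeldt~\cite{bh} & all & $\Omega((\log k/\log\log k)^2)$\\
Gabow~\cite{gabow}, Gabow and Nie~\cite{gn} & all & $\exp(\Omega(\sqrt{\log k}))$\\
Feder and Motwani~\cite{fm} & Hamiltonian & $n^{\Omega(1/\log\log n)}$\\
Feder et al.~\cite{fms} & Hamiltonian, $\Delta=3$ & $n^{0.315}$\\
Chen et al.~\cite{cgyz} & 3-connected & $n^{\Omega(1/\log\Delta)}$\\
This paper & fixed $\Delta$ & $k^{1-\epsilon}$\\
\bottomrule
\end{tabular}
\end{table}

Several ideas that we use are known. Gabow~\cite{gabow} combined recursively computed paths by finding cycles through prescribed vertices. Jansen, Pilipczuk, and Wrochna~\cite{jpw} applied unbreakable tree decompositions to \kpath. Replacing a short arc between two nearby attachments by a long detour is a classical step, and it also appears in~\cite{alsx}. Passing to a uniform subtree by pigeonholing is a standard device in multiscale analysis. Our main additions are a procedure that merges many cycles with almost no loss, and an analysis that combines it with dynamic programming over small cuts.

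\section{Preliminaries}

Graphs are simple and undirected, ``disjoint'' means vertex-disjoint, and logarithms have base 2. For a vertex set $S$, let $d(S)$ be the number of edges with exactly one end in $S$. A subscript names the graph when needed. In a connected graph, the sets with $d(S)\le c$ can be listed in polynomial time for fixed $c$. A \emph{separation} is a pair $(A,B)$ of sets that cover the vertices, with no edge between $A\setminus B$ and $B\setminus A$. Its \emph{order} is $|A\cap B|$.

We use four known results.

\begin{theorem}[Robertson and Seymour~\cite{rs}]\label{thm:rs}
For fixed $c$, each of the following objects can be found in polynomial time if it exists: a cycle that contains at most $c$ given disjoint paths (possibly single vertices); a path that contains them in a given order; a minor model of a given graph with at most $c$ vertices in which prescribed branch sets contain prescribed vertices.
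\end{theorem}

\begin{theorem}[Lov\'asz~\cite{lovasz}, Cherkassky~\cite{cherkassky}]\label{thm:lc}
Given a multigraph with terminals, one can find in polynomial time a fractional packing of paths with the following properties. Each path joins two distinct terminals and has no inner terminal. Each edge has load at most 1. For every terminal $v$, the paths ending at $v$ have total value equal to the minimum size of an edge cut separating $v$ from the other terminals.
\end{theorem}

\begin{theorem}[Marx, Seymour, and Wollan~\cite{msw}]\label{thm:grid}
For all $1\le a\le g$ there is $\theta$ such that the following holds. Let $\mathcal T$ be a tangle of order at least $\theta$, and let $Z$ be a set of $a$ vertices such that no $(A,B)\in\mathcal T$ of order less than $a$ has $Z\subseteq A$. Then there is a minor model of the $g\times g$ grid in which each of the first $a$ branch sets of the first column contains a vertex of $Z$.
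\end{theorem}

\begin{theorem}[Cygan et al.~\cite{clpps}]\label{thm:td}
For every $h$ there is $h'$ such that, given a connected graph, one can compute in polynomial time a rooted tree decomposition with the following properties. Adjacent bags share at most $h'$ vertices. For each node, the vertices that occur in its subtree but not in the bag of its parent induce a connected subgraph. For every bag and every separation $(A,B)$ of order at most $h$, one of $A\setminus B$ and $B\setminus A$ contains at most $h'$ vertices of the bag.
\end{theorem}

\begin{definition}
A vertex set $X$ is \emph{$(q,\tau)$-unbreakable} if every set $S$ with $d(S)\le\tau$ satisfies $|X\cap S|\le q$ or $|X\setminus S|\le q$. If also $|X|\ge4(q+\tau)$, we call $S$ \emph{small} when $d(S)\le\tau$ and $|X\cap S|\le q$. A separation $(A,B)$ is small if $A$ is small.
\end{definition}

A set $S$ with $d(S)\le\tau$ and $|X\setminus S|>q$ is small. Hence, by induction, a union of small sets $S_i$ is small if $\sum_i d(S_i)\le\tau$. If the maximum degree is $\Delta$, then exactly one side of each separation of order at most $\tau/\Delta$ is small, and no three small sets cover the graph. Thus the small separations of order at most $\tau/\Delta$ form a tangle.

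\begin{definition}
A \emph{hierarchy} of a connected graph $G=(V,E)$ is a laminar family $\cL$ of connected vertex sets that includes $V$ and all singletons. Its \emph{width} is $\max_{R\in\cL}d(R)$. The \emph{children} of $R\in\cL$ are the maximal members properly contained in $R$. We write $X(R)$ for the set of ends of the edges that join different children of $R$.
\end{definition}

In a hierarchy of width $T$, a child of $R$ contains at most $T$ vertices of $X(R)$. A path in $R$ that does not lie within one child has a vertex of $X(R)$ in every child that it meets.

\begin{lemma}\label{lem:hier}
For all $T,\tau$ there are $T',q$ such that any hierarchy $\cL$ of width at most $T$ can be extended in polynomial time to a hierarchy $\cL'$ of width at most $T'$ in which every set $X(R)$ is $(q,\tau)$-unbreakable in $G$.
\end{lemma}
\begin{proof}
For each non-singleton $R_0\in\cL$, call its children \emph{atoms}, and let $\Gamma$ be obtained from $G[R_0]$ by contracting every atom. Apply Theorem~\ref{thm:td} to $\Gamma$ with $h=2\tau$. For each node $v$, let $R_v$ be the union of the atoms that occur in the subtree of $v$ but not in the bag of its parent. Add the nonempty sets $R_v$ to the hierarchy. They are connected and laminar, and $d(R_v)\le(h'+1)T$.

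Every non-singleton $R\in\cL'$ is a set $R_v$ consisting of at least two atoms, for some $R_0$. Take the lowest such $v$. The children of $R$ are atoms of the bag of $v$ and sets $R_{v'}$ for children $v'$ of $v$. The latter are pairwise nonadjacent. So every edge between different children of $R$ leaves an atom of the bag.

Let $d(S)\le\tau$, and call an atom \emph{cut} if it contains an end of an edge leaving $S$. Let $A$ consist of the cut atoms and those inside $S$, and let $B$ consist of the cut atoms and those outside $S$. Atoms are connected, so $(A,B)$ is a separation of $\Gamma$ of order at most $2\tau$. By symmetry, assume that $A$ contains at most $h'+2\tau$ atoms of the bag. Every vertex of $X(R)\cap S$ is an end of an edge leaving one of these atoms. Hence $|X(R)\cap S|\le2T(h'+2\tau)$.
\end{proof}

\section{Overview}

Suppose first that small edge cuts split the optimal path into a bounded number of parts of similar length. We can guess the cuts, solve each part recursively, and connect the results using Theorem~\ref{thm:rs}. A recursive call has to respect the way in which the rest of the path enters and leaves its part. We record this by a bounded number of \emph{mandatory links}.

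Suppose next that there are no such cuts over a long range of scales. The part then contains many well-connected pieces, and the recursion supplies a long path in each. We do not try to follow the optimum. Instead, we close the paths into disjoint cycles and merge the cycles in rounds. A round multiplies the length of the cycles by a large constant $K$ and keeps an $\Omega(1/\log K)$ fraction of their total length. Starting from $m$ pieces, we therefore collect about $m^{1-\epsilon}$ of them. A cycle through the mandatory links is maintained throughout, and it eventually absorbs the others.

The two methods do not fit together directly. Merging needs connectivity much larger than the number of mandatory links, and closing the paths needs connectivity much larger than the cuts around the pieces. There is thus a band of cut sizes that neither method handles. We use a rapidly growing sequence of thresholds $T_0,\ldots,T_J$. Each scale of the optimal path lies in the band of at most two thresholds. For some threshold only an $\epsilon$ fraction of the scales lie in the band, and we can afford to lose those scales completely.

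\section{The algorithm}

Sections~\ref{sec:merge}--\ref{sec:close} give three subroutines, each for a graph $H$ of maximum degree at most $\Delta$. Section~\ref{sec:table} describes the algorithm, and Section~\ref{sec:analysis} analyzes it.

\subsection{Merging cycles}\label{sec:merge}

\begin{lemma}\label{lem:merge}
For all $\Delta,t,\epsilon$ there are $B$ and $c_1>0$ such that the following holds for every $q\ge1$. Let $X$ be $(q,B)$-unbreakable in $H$. Let $P$ be a cycle that contains at least $2q$ vertices of $X$ and a set $F$ with $1\le|F|\le t$. Let $\cC$ be a nonempty family of cycles, disjoint from each other and from $P$, each with at least $3q$ vertices of $X$ and at least $\ell\ge1$ vertices of a set $W$. If the cycles of $\cC$ contain $m\ell$ vertices of $W$ in total, then a cycle through $F$ with at least $c_1\ell m^{1-\epsilon}$ vertices of $W$ can be found in polynomial time.
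\end{lemma}
\begin{proof}
Let $K\ge2$ be a power of two with $5000\log K\le K^\epsilon$, and set
\[
p=128K,\qquad \beta=1024\,p\,(2t+18)K\log K,\qquad B=8\Delta\beta(8K+t+4)(t+1).
\]
The \emph{weight} of a subgraph is its number of vertices in $W$. We work in rounds. At the start of a round, $P$ and $\cC$ satisfy the conditions on $X$ and $F$, every cycle of $\cC$ has weight at least $w$, and their total weight is $\omega$. We remove from $W$ all vertices that are not on these cycles. The round has one of two outcomes. It \emph{succeeds} if it finds a cycle through $F$ of weight at least $\omega/K^\epsilon$. Otherwise it produces new $P$ and $\cC$ with $w$ replaced by $Kw$ and with total weight at least $\omega/K^\epsilon$.

This suffices. Initially $w=\ell$ and $\omega=m\ell$. After $r$ unsuccessful rounds we have $K^r\ell\le\omega\le m\ell$, so $K^r\le m$ and $\omega\ge\ell m^{1-\epsilon}$. Thus some round succeeds, and we can take $c_1=K^{-\epsilon}$.

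We now describe a round. Let $\mu=\omega/w$, so that $|\cC|\le\mu$. An arc of a cycle is \emph{light} if its interior has weight at most $w/8$, contains no vertex of $F$, and contains at most a third of the vertices of $X$ on the cycle. A cycle of weight $z$ can be partitioned into at most $8z/w+t+4$ light arcs. A cycle of $\cC$ is \emph{short} if its weight is less than $Kw$.

\emph{Step 1: absorption.} Suppose that two disjoint paths join a light arc of a short cycle to a light arc of another cycle of $\cC\cup\{P\}$, and that their inner vertices lie on none of the cycles. Merge the two cycles along these paths, dropping the two subarcs between their ends. The result replaces the second cycle. It has at least $\frac23(3q+2q)\ge3q$ vertices of $X$, and at most $w/4$ weight is lost. Repeat while possible. The total loss is at most $\omega/4$.

If $P$ now has weight at least $\omega/4$, the round succeeds. If the cycles of $\cC$ that are not short have total weight at least $\omega/4$, they form the new family. Otherwise the short cycles have total weight at least $\omega/4$. Then for some $w_1$ with $w\le w_1\le Kw$, there are $\nu$ short cycles of weight in $[w_1,2w_1)$, where $\nu w_1\ge\omega/(8\log K)$. Call them \emph{eligible}.

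\emph{Step 2: legs.} Contract every cycle of $\cC\cup\{P\}$ to a terminal. Since $X$ is unbreakable, more than $B$ edges are needed to separate a terminal from the others. Apply Theorem~\ref{thm:lc}, and assign to each eligible cycle paths of total value $B$ that end at it. Make each eligible cycle a \emph{source} with probability $1/2$, independently. The assigned paths that go from their source to a non-source have expected value at least $\nu B/4$. Fix such a choice by conditional expectations.

Each vertex of $H$ has load at most $\Delta$. Dividing by $\Delta$ and using the integrality of flows, we obtain at least $\nu B/(4\Delta)$ disjoint paths from sources to non-sources, with at most $B/\Delta$ from each source and no inner vertex on a cycle. Call these paths \emph{legs}. At least $\nu/8$ sources have at least $B/(8\Delta)$ legs each.

Partition $P$ into at most $t$ arcs, called \emph{strands}, each having no vertex of $F$ in its interior. Each of these sources has $\beta$ legs that start in one light arc and either all avoid $P$ or all end on one strand. Keep $\nu'\ge\nu/16$ sources that are all of the first kind or all of the second kind, with these $\beta$ legs each. Note that $\mu\le128\nu'K\log K$.

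\emph{Step 3: targets.} If the legs avoid $P$, let the \emph{targets} be the cycles on which they end.

Otherwise, each source defines the shortest interval of its strand that contains the ends of its legs. A minimal subfamily of these intervals with the same union splits into two families of pairwise disjoint intervals. Choose a family that covers at least $\nu'\beta/2$ ends of legs. In $P$, replace each chosen interval by the path through its two extreme legs and around its source, dropping only part of a light arc of the source. The new $P$ contains $F$ and at least $2q$ vertices of $X$.

If at least $\nu'/4$ intervals were chosen, the new $P$ has weight at least $\frac78w_1\nu'/4$, and the round succeeds. If not, discard the sources that were used. Let the targets be the interiors of the chosen intervals. At least $\nu'\beta/4$ legs of the remaining sources end on them.

In both cases, the targets, the legs ending on them, and the sources of these legs are disjoint from the current $P$.

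\emph{Step 4: long cycles.} The targets can be partitioned into at most $(2t+18)\mu$ arcs that were light at the end of Step 1. Cut each arc into \emph{windows}, which are subarcs containing exactly $p$ ends of legs, leaving fewer than $p$ ends unused. By the choice of $\beta$, at least $\nu'\beta/8$ legs end in windows. Because Step 1 terminated, no window receives two legs of the same source. So the legs form a simple bipartite graph on the sources and the windows, with at most $\nu'+\nu'\beta/p\le2\nu'\beta/p$ vertices.

While this graph has at least $\nu'\beta/16$ edges, it has a subgraph of minimum degree at least $p/32=4K$, and hence a cycle through at least $2K$ sources. Record such a cycle and delete its vertices. This removes at most $2\beta$ edges per source on the cycle. The recorded cycles therefore contain at least $\nu'/32$ sources.

They correspond to disjoint cycles of $H$ that contain all of each of their sources except part of a light arc. Each has weight at least $2K\cdot\frac78w\ge Kw$ and has at least $4q$ vertices of $X$. Their total weight is at least $\frac78w_1\nu'/32\ge\omega/(5000\log K)$. They form the new family.
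\end{proof}

\subsection{Routing the mandatory vertices}\label{sec:frame}

To apply Lemma~\ref{lem:merge}, we need a cycle $P$ through $F$ that does not obstruct the construction of $\cC$. We will choose it among many almost disjoint alternatives.

\begin{definition}
A \emph{$(\rho,\kappa)$-frame} for $F$ consists of a set $A$ with $d(A)\le\kappa$, at most $\kappa$ disjoint connected sets outside $A$ called \emph{cells}, and $\rho$ cycles through $F$. Each cycle \emph{owns} some cells and is contained in the union of $A$ and these cells. Each cell is owned by at most two cycles.
\end{definition}

\begin{lemma}\label{lem:frame}
For all $\Delta,t,\rho$ there are $\kappa,\tau^*$ and a polynomial-time algorithm that, given a connected graph $H$ and a set $F$ with $1\le|F|\le t$, lists $(\rho,\kappa)$-frames for $F$ with the following guarantee. Suppose that $X$ is $(q,\tau)$-unbreakable, $\tau\ge\tau^*$, $|X|\ge5(q+\tau)$, and some cycle through $F$ has more than $q$ vertices of $X$. Then the set $A$ of some listed frame is small.
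\end{lemma}
\begin{proof}
The orders of all separations below are bounded in terms of $\Delta,t,\rho$, and we take $\tau^*$ large compared with these bounds.

Let $(A_0,B_0)$ be a small separation with $N[F]\subseteq A_0$ of minimum order $a$, and let $S=A_0\cap B_0$. Then $a\le(\Delta+1)t$. The given cycle is not contained in $A_0$. Its edges inside $A_0$ therefore form disjoint \emph{near paths}, which contain $F$ and have their ends in $S$.

\emph{Spreading the ends.} Let $r=a\rho$. Given $Z\supseteq A_0$, assign cost $r$ to the vertices of $Z$ and cost 1 to all others. The cost of a separation $(A,B)$ is the total cost of $A\cap B$. Consider the small separations with $A\supseteq A_0$. Start with $Z=A_0$. While their minimum cost is less than $ra$, take one of minimum cost with $A$ maximal, and add $A$ to $Z$.

Each iteration increases the minimum cost. Indeed, suppose that the new cost of $(A',B')$ is at most the old minimum. Then it was a minimizer before. By submodularity, so was $(A\cup A',B\cap B')$, and hence $A'\subseteq A$. But then all of $A'\cap B'$ is now in $Z$, so its new cost is at least $ra$, a contradiction. Thus there are at most $ra$ iterations, and the final $Z$ is a small set with $d(Z)$ bounded in terms of $\Delta,t,\rho$.

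Among the small separations with $Z\subseteq A_1\setminus B_1$, choose $(A_1,B_1)$ of minimum order $a'$. We have $a'\le d(Z)$, as $(N[Z],V(H)\setminus Z)$ is a candidate. Let $S'=A_1\cap B_1$.

In $H[B_0\cap A_1]$, give capacity 1 to the vertices of $Z$ and capacity $1/r$ to the others. A vertex cut between $S$ and $S'$ of capacity less than $a$ would give a small separation $(A,B)$ with $A_0\subseteq A\subseteq A_1$ and cost less than $ra$. So there is a flow of value $a$ from $S$ to $S'$. It is a convex combination of integral flows. This gives a distribution on systems of $a$ disjoint $S$--$S'$ paths in which each vertex of $S'$ is used with probability at most $1/r$. Since $r=a\rho$, we can greedily choose $\rho$ systems whose sets of ends in $S'$ are pairwise disjoint.

\emph{Closing the cycles.} The set $X\cap B_1$ is $(q,\tau/2)$-unbreakable in $H[B_1]$ and defines a tangle there. No small separation $(A,B)$ of $H[B_1]$ of order less than $a'$ has $S'\subseteq A$, since $(A\cup A_1,B)$ would contradict the choice of $(A_1,B_1)$. By Theorem~\ref{thm:grid}, $H[B_1]$ has a grid model of side $a'+a\rho+1$ whose first $a'$ rows start at the vertices of $S'$. Its branch sets are the cells, and the set of the frame is $A_1\setminus B_1$.

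Reserve $a$ columns, other than the first, for each of the $\rho$ systems. A system extends the near paths to paths whose ends lie in distinct rows. While there are at least four unmatched ends, some two of them are consecutive in the order of the rows and belong to different paths. Join these two by following their rows to the leftmost unused reserved column and then following that column. Finally, join the last two ends in the same way. The connections are disjoint, since rows between the two ends were used only up to earlier columns. We obtain a cycle through $F$. It owns the cells in its rows and its reserved columns, so each cell has at most two owners.

The construction works for every grid model with the given roots. The algorithm therefore tries all sets $A$ with $d(A)\le\kappa$ and all sequences of at most $\kappa$ roots, finds one model in $H-A$ for each admissible grid size, tries all assignments of owners, and searches for the cycles. All searches use Theorem~\ref{thm:rs}.
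\end{proof}

\subsection{Closing paths into cycles}\label{sec:close}

\begin{definition}
A \emph{$c$-dumbbell} is a path divided into three nonempty subpaths, a \emph{bar} between two \emph{wings}, together with a set $N$, its \emph{sleeve}. The sleeve contains the bar and has $d(N)\le c$. Moreover, $d(S)>400c$ for every set $S$ that contains all vertices of one wing outside $N$ and no vertex of the other wing outside $N$. The \emph{territory} of the dumbbell is the union of the path and the sleeve.
\end{definition}

\begin{lemma}\label{lem:close}
There is $c_2>0$, depending only on $\Delta$, such that the following holds. Suppose we are given a $(32c,\kappa)$-frame and $m\ge4000\kappa$ $c$-dumbbells whose territories are disjoint from each other and from $A$. Then we can find in polynomial time a cycle $P$ of the frame and a family of cycles, disjoint from each other and from $P$, such that each contains a bar and together they contain at least $c_2m$ bars.
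\end{lemma}
\begin{proof}
Discard the at most $\kappa$ dumbbells whose sleeve contains a cell. Each other sleeve meets at most $c$ cells. Choose eight cycles of the frame at random and call their cells \emph{active}. A sleeve meets an active cell with probability at most $2c\cdot8/(32c)=1/2$. So for some choice we can keep $m_1\ge m/4$ dumbbells whose sleeves meet no active cell.

Let $H_0$ be obtained from $H$ by deleting $A$, the active cells, and the bars of these dumbbells. An \emph{end} is the vertex of a wing next to its bar. If an end lies in an active cell, or its component in $H_0$ is adjacent to one, assign one such cell to the end. A random one of the eight cycles owns a given cell with probability at most $1/4$. Hence we can choose $P$ among them, and $m_2\ge m_1/2$ \emph{good} dumbbells, so that $P$ owns no cell assigned to an end of a good dumbbell. Let $H_1$ be obtained from $H$ by deleting $A$, the cells of $P$, and the $m_1$ bars.

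Consider a good dumbbell whose ends lie in different components of $H_1$, and let $C$ be one of these components. If its end was assigned a cell, then $C$ contains that cell. Otherwise $C$ is a component of $H_0$ whose neighbors all lie in $A$ and the bars. It then contains the whole wing of this end and is disjoint from the other wing. Let $N^*$ be the union of the $m_1$ sleeves. By the definition of a dumbbell, $d(C\setminus N^*)>400c$, and every edge leaving $C\setminus N^*$ enters $N^*\cup A$. Call components of these two kinds \emph{special}. Their number is at most
\[
\kappa+\frac{cm_1+\kappa}{400c}\le\frac{m_1}{200}.
\]

From now on consider only the good dumbbells. Call a component of $H_1$ \emph{poor} if it contains fewer than eight ends. The special poor components contain fewer than $m_2/10$ ends. Suppose that at least $m_2/2$ dumbbells have an end in a poor component. Then at least $2m_2/5$ have both ends in the same poor component. At least $m_2/10$ components occur in this way, and each closes one bar into a cycle.

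Otherwise, at least $m_2/2$ dumbbells have both ends in components that are not poor. Using spanning trees, partition these components into connected parts with between 8 and $15\Delta$ ends. Form a multigraph whose vertices are the parts and whose edges are the bars joining them. It has at most $m_2/4$ vertices, at least $m_2/2$ edges, and maximum degree at most $15\Delta$. Repeatedly record a cycle, allowing loops and pairs of parallel edges, and delete its vertices. At least $m_2/4$ edges are deleted before a forest remains. The recorded cycles thus contain at least $m_2/(60\Delta)$ bars, and they give the required cycles of $H$.
\end{proof}

\subsection{Algorithm for {\mdseries\linked}}\label{sec:table}

Let $G$ be the input graph, which we may assume to be connected. Assume $\epsilon\le1/10$, and set $D=\lceil1/\epsilon\rceil$ and $J=2D+1$.

Let $\cL_0$ consist of $V$ and the singletons, and let $T_0=\Delta$. For $i=1,\ldots,J$, choose $\tau_i$ sufficiently large in terms of $\Delta$, $\epsilon$, and the constants of smaller index. Lemma~\ref{lem:hier} extends $\cL_{i-1}$ to a hierarchy $\cL_i$ of width at most $T_i\ge T_{i-1}$ whose sets $X_i(R)$ are $(q_i,\tau_i)$-unbreakable, with $q_i\ge1$. Last, choose an integer $\Lambda$ sufficiently large in terms of all these constants.

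For a given $j\in\{0,\ldots,J-2\}$, we abbreviate
\begin{gather*}
q=q_{j+1},\qquad T=T_{j+1},\qquad c=(3q+T)T,\qquad \tau=\tau_{j+2}/2,\\
n_0=c+q_{j+2}+1,\qquad n_1=(T+1)n_0+T,\qquad n_2=2n_1+T.
\end{gather*}
Let $B$ be the constant of Lemma~\ref{lem:merge} for $(\Delta+2,3T_j,\epsilon)$. Let $\kappa,\tau^*$ be the constants of Lemma~\ref{lem:frame} for $(\Delta+2,3T_j+2q,32c)$. The requirements on the $\tau_i$ are that, for every $j$,
\[
\tau_{j+1}\ge2B\qquad\text{and}\qquad\tau\ge\max\{400c,\ \tau^*,\ B+15T(\Delta+2)\}.
\]
Each of these bounds involves only constants of smaller index.

An instance of \linked\ consists of a connected set $Y\subseteq V$ with $d(Y)\le3T_J$ and at most $3T_J$ \emph{links}, of which at least one is \emph{mandatory}. A link joins two vertices of $Y$, possibly equal, through two new inner vertices. Each vertex of $Y$ is incident with at most two edges of links. Let $H$ be $G[Y]$ together with the links, and let $F$ contain one inner vertex of each mandatory link. A \emph{solution} is a cycle of $H$ through $F$. Its \emph{value} is its number of vertices in $Y$, and its \emph{segments} are the paths left after deleting the inner vertices of links.

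The instance is \emph{$j$-bounded} if $d(Y)\le3T_{j+1}$ and it has at most $3T_{j+1}$ links, of which at most $3T_j$ are mandatory. Its \emph{rim} consists of the vertices of the links and the vertices of $Y$ that have a neighbor in $V\setminus Y$. The rim of a $j$-bounded instance has at most $15T_{j+1}$ vertices.

There are polynomially many instances. The algorithm processes them in order of increasing $|Y|$. For each instance it stores the best solution produced by the following two rules.

\paragraph{Rule 1.} Choose at most $\Lambda^{D^3}$ stored solutions, possibly none, for pairwise disjoint proper subsets of $Y$. Search for a solution that contains all their segments. Do this for every choice.

\paragraph{Rule 2.} Try every $j$ for which the instance is $j$-bounded, every $R\in\cL_{j+1}$, every $\ell\le n$, every $Z\subseteq V(H)$ with $d_H(Z)\le\tau$, every set $F'$ of $2q$ vertices, and every frame that Lemma~\ref{lem:frame} lists for $F\cup F'$. Let $A$ be the set of the frame.

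A \emph{candidate} is a pair $(Q,U)$ with the following properties.
\begin{enumerate}
\item $Q\in\cL_{j+2}$ is a union of at least two children of $R$ in $\cL_{j+1}$.
\item $U\subseteq Y\setminus(A\cup Z)$ is a union of at most $n_2$ children of $Q$ in $\cL_{j+2}$.
\item Some stored solution, for a child of $R$ that is contained in $U$, has a segment $\pi$ with at least $\ell$ vertices that extends to a path of $G[U]$ with at least $n_0$ vertices of $X_{j+2}(Q)$ on each side of $\pi$.
\end{enumerate}
The children of $Q$ are unions of children of $R$, so $X_{j+2}(Q)\subseteq X_{j+1}(R)$. Candidates can be recognized using Theorem~\ref{thm:rs}.

Go over the candidates in order of increasing $|Q|$, and pick each one whose set $U$ is disjoint from those already picked. In the path of each picked candidate, extend $\pi$ to a minimal subpath with at least $3q$ vertices of $X_{j+1}(R)$. This subpath is the bar, the remaining two subpaths are the wings, and the union of the children of $R$ that meet the bar is the sleeve. Put $\ell$ vertices of each $\pi$ into $W$. Apply Lemma~\ref{lem:close}, and then apply Lemma~\ref{lem:merge} with
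\[
X=(X_{j+1}(R)\cap Y)\setminus Z.
\]
If a hypothesis of either lemma fails, abandon the attempt.

\medskip
Both rules take polynomial time. To find a path between $x$ and $y$, we take the stored solution for $Y=V$ with a single mandatory link joining $x$ and $y$.

\subsection{Analysis}\label{sec:analysis}

Fix a path between $x$ and $y$ on $k$ vertices, and let $\Lambda^h\le k<\Lambda^{h+1}$. Its first $\Lambda^h$ vertices form the \emph{interval} of height $h$. Each interval of height $s\ge1$ is split into $\Lambda$ consecutive \emph{subintervals} of height $s-1$ and equal size. The \emph{type} of a subinterval is the least $i$ such that some member of $\cL_i$ contains it but not its parent, or $J+1$ if there is no such $i$. Let $R_i(I)$ be the smallest member of $\cL_i$ containing $I$. Thus a subinterval has type greater than $i$ exactly when $R_i$ has the same value on it and on its parent.

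\begin{lemma}\label{lem:uniform}
One can select a subtree of the tree of intervals, containing the root, so that for $s=1,\ldots,h$ every selected interval of height $s$ has exactly $b_s$ selected subintervals, all selected intervals of height $s-1$ have the same type $c_s$, and $b_1\cdots b_h\ge\Lambda^{(1-\epsilon/2)h}$.
\end{lemma}
\begin{proof}
For $s=1,\ldots,h$, keep the most frequent type among the surviving intervals of height $s-1$. Group their parents by the number of surviving subintervals, rounded down to a power of two. Keep the group with the most subintervals, and trim each of its members to that power of two. At each height, the number of surviving leaves drops by a factor of at most $2(J+2)(\log\Lambda+1)\le\Lambda^{\epsilon/2}$.
\end{proof}

We call $c_s$ the type of \emph{step} $s$. Note that $c_1=0$. Step $s$ is \emph{rich} if $b_s\ge\sqrt\Lambda$. By Lemma~\ref{lem:uniform}, at most $\epsilon h$ steps are not rich. Among the $2D$ possible values of $j$, fix one for which at most $\epsilon h$ steps have type $j+1$ or $j+2$. A step is \emph{bad} if it has one of these two types or is not rich.

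Let $g(s)$ be the minimum stored value over all $j$-bounded instances that have a solution containing a selected interval of height $s$ as a subpath. Then $g(0)\ge1$ and $g(s)\ge g(s-1)$. In the next two proofs, we fix such an instance and a selected interval $I$ of height $s$ on one of its solutions. The constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ do not depend on $\Lambda$.

\begin{lemma}\label{lem:exact}
If $c_u\le j$ and $0\le s-u<D^3$, then $g(s)\ge b_u\cdots b_s\cdot\Lambda^{-2}g(u-1)$.
\end{lemma}
\begin{proof}
Let $N=b_u\cdots b_s$. We may assume $N\ge\Lambda^2$. Consider the $N$ selected intervals $I'\subseteq I$ of height $u-1$. The parent of $I'$ contains an edge leaving $R_j(I')$. Hence at most $T_j\Lambda$ of them have the same set $R_j(I')$. Keep one interval for each set.

At most $T_j$ of the intervals contain an edge leaving a given set. We can therefore keep a $1/(2T_j+1)$ fraction of them so that none contains an edge leaving the set of another. For each kept $I'$, remove from $R_j(I')$ the maximal kept sets properly contained in it. By the minimality of $R_j(I')$, these sets are disjoint from $I'$. Let $Y(I')$ be the component of the remainder that contains $I'$. The sets $Y(I')$ are disjoint. For at least two thirds of them at most two sets were removed, so $d(Y(I'))\le3T_j$.

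Keep only these, and discard those that meet the rim. The others are contained in $Y$. Their number is $\Omega(N/\Lambda)-O(1)\ge2N/\Lambda^2$.

Process the remaining sets one at a time, starting from the solution that contains $I$. For a set $Y(I')$, replace each part of the current cycle outside it by a mandatory link. This is a $j$-bounded instance with a solution containing $I'$, so its stored value is at least $g(u-1)$. Substitute the stored segments into the current cycle. The result is again a solution, and it is unchanged outside $Y(I')$. At the end we have a solution containing all the substituted segments. Rule 1 finds such a solution.
\end{proof}

\begin{lemma}\label{lem:tough}
Let $u<s'\le s$. Suppose that $c_u\le j+1$, that steps $u+1,\ldots,s$ have type greater than $j+1$, and that steps $s'$ and $s$ are not bad. Then $g(s)\ge(b_{s'}\cdots b_s)^{1-\epsilon}\Lambda^{-1}g(u-1)$.
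\end{lemma}
\begin{proof}
Let $N=b_{s'}\cdots b_s$, $R=R_{j+1}(I)$, and $\ell=\lceil g(u-1)/T\rceil$. We describe the other choices for which Rule 2 succeeds.

\emph{The sets $Z$ and $F'$ and the frame.} Let $X^*=X_{j+2}(R_{j+2}(I))\cap Y$. Since $d(Y)\le3T\le\tau$, this set is $(q_{j+2},\tau)$-unbreakable in $H$. Step $s$ has type greater than $j+2$, so each of the $b_s\ge\sqrt\Lambda$ selected subintervals of $I$ contains a vertex of $X^*$. Below, ``small'' refers to $X^*$ in $H$. A small set meets $O(1)$ of these subintervals, because each one that it meets either contains an edge leaving it or contributes a vertex of $X^*$ to it.

The rim is small. Let $Z$ be a small set containing the rim with $d_H(Z)$ minimum. We claim that the set $X$ of Rule 2 is $(q,B)$-unbreakable in $H$. Let $d_H(S)\le B$. Passing to the complement if necessary, assume that $S$ is small. Then $Z\cup S$ is small, so $d_H(Z\cup S)\ge d_H(Z)$. It follows that at most $B$ edges join $Z$ to $S\setminus Z$. As $S\setminus Z$ avoids the rim, $d_G(S\setminus Z)\le2B\le\tau_{j+1}$. More than $q$ vertices of $X^*\subseteq X_{j+1}(R)$ lie outside $S$. Hence $S\setminus Z$ has at most $q$ vertices of $X_{j+1}(R)$, which proves the claim.

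Let $F'$ consist of $2q$ vertices of $(X^*\cap I)\setminus Z\subseteq X$. The solution containing $I$ passes through $F\cup F'$. By Lemma~\ref{lem:frame}, some listed frame has a small set $A$.

\emph{Stretches.} Consider a selected interval $K\subseteq I$ of height $s'$, and let $Q=R_{j+2}(K)$. Call the sets $Q$ that arise in this way \emph{relevant}. There are at most $N/\sqrt\Lambda$ of them, and each is a union of at least two children of $R$. Every selected subinterval of $K$ contains a vertex of $X_{j+2}(Q)$.

In each selected subinterval of $K$, except the first $n_1$ and the last $n_1$, choose a selected interval $I'$ of height $u-1$. Since $c_u\le j+1$, it lies in a child of $R$. The \emph{stretch} of $I'$ is the minimal subpath of $K$ that contains $I'$ and $n_1$ vertices of $X_{j+2}(Q)$ on each side of it. Let $U$ be the union of the children of $Q$ that the stretch meets. There are at least two and at most $n_2$ such children.

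There are $N-O(N/\sqrt\Lambda)$ stretches in total, and every edge lies in $O(1)$ of them. A stretch for $Q$ that meets a child of $Q$ contains an edge leaving that child. So every child of $Q$ meets $O(1)$ stretches for $Q$.

Let $S=(A\cup Z)\cap Y$, and note that $d_G(S)=O(1)$. We discard three kinds of stretches.
\begin{enumerate}
\item Stretches that meet $S$. Only $O(1)$ of them contain an edge leaving $S$. For the others, $I'$ lies in one of the $O(1)$ selected subintervals of $I$ that meet $S$. This accounts for $O(N/b_s)$ stretches.
\item Stretches for which a child in $U$ contains both ends of an edge leaving $S$. There are $O(1)$ of them for each relevant set.
\item Stretches for which a child in $U$ contains a relevant set. The number of pairs consisting of a relevant set and such a child is at most the number of relevant sets.
\end{enumerate}
In total $O(N/\sqrt\Lambda)$ stretches are discarded. Children are connected, so each remaining $U$ avoids $S$. In particular it avoids the rim, and therefore $U\subseteq Y\setminus(A\cup Z)$. Remaining sets $U$ that belong to different relevant sets are disjoint, and each meets $O(1)$ others that belong to the same relevant set. Hence $\Omega(N)$ of them are pairwise disjoint.

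\emph{Each remaining pair $(Q,U)$ is a candidate.} Let $Y'$ be the child of $R$ containing $I'$. It has at most $T$ leaving edges and at most $T$ vertices of $X_{j+2}(Q)$. By the choice of $n_1$, on each side of $I'$ the stretch has a maximal subpath avoiding $Y'$ with at least $n_0$ vertices of $X_{j+2}(Q)$. Shorten the stretch so that it begins and ends with these two subpaths.

Define an instance on $Y'$ as follows. Each excursion of the shortened stretch between consecutive visits to $Y'$ becomes a link that is not mandatory. One mandatory link joins the last exit from $Y'$ to the first entry. This instance is $j$-bounded and has a solution containing $I'$. Its stored solution thus has value at least $g(u-1)$. It has at most $T$ segments, so some segment $\pi$ has at least $\ell$ vertices. Replace the other links of this solution by their excursions, and replace the mandatory link by the two outer subpaths. The result is the required path in $G[U]$.

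\emph{Rule 2 picks $\Omega(N)$ candidates.} Each candidate $(Q,U)$ in our disjoint family meets a picked candidate $(Q',U')$ with $Q'\subseteq Q$. A picked candidate is charged in this way by at most $n_2$ members with $Q=Q'$. It is charged by at most one member with $Q\ne Q'$, because such a member has $U\supseteq Q'$.

\emph{The picked candidates are $c$-dumbbells.} A bar meets at most $3q+T$ children of $R$. Its sleeve therefore has at most $c$ leaving edges and at most $c$ vertices of $X_{j+1}(R)$. Each wing then has more than $q_{j+2}$ vertices of $X_{j+2}(Q)$ outside the sleeve. A set that separates these vertices of one wing from those of the other has more than $\tau_{j+2}-d(Y)\ge\tau\ge400c$ leaving edges in $H$. Each territory lies in its set $U$.

Since $N\ge\sqrt\Lambda$, Lemma~\ref{lem:close} applies. It gives a cycle $P$ through $F\cup F'$ and a family of cycles containing $\Omega(N)$ bars. The cycle $P$ has at least $2q$ vertices of $X$. Every bar has at least $3q$ vertices of $X$ and $\ell$ vertices of $W$. Lemma~\ref{lem:merge} now gives a solution of value $\Omega(\ell N^{1-\epsilon})$, which is at least $N^{1-\epsilon}g(u-1)/\Lambda$.
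\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\phi(s)=\log_\Lambda(b_1\cdots b_s/g(s))$, so $\phi(0)\le0$. We descend from height $h$ to height 0, and we call an upper bound on $\phi(s)-\phi(\tilde s)$ the \emph{cost} of moving from $s$ to $\tilde s$. There are three moves. We can \emph{skip} a step at cost 1. Lemma~\ref{lem:exact} moves from $s$ to $u-1$ at cost 2. Lemma~\ref{lem:tough} moves from $s$ to $u-1$ at cost $\epsilon(s-s'+1)+1+(s'-u)$.

Suppose that we are at height $s>D^3$. If some step $u$ with $D\le s-u<D^3$ has type at most $j$, apply Lemma~\ref{lem:exact}. This costs at most $2\epsilon$ per step passed.

Otherwise, let $u_0$ be the highest step of type at most $j$ with $u_0\le s-D$. It exists because $c_1=0$, and $u_0\le s-D^3$. Skip $D$ steps, and then descend to height $u_0-1$ as follows. If the current step is bad or is $u_0$, skip it. If not, let $u$ be the highest step below it of type at most $j+1$, let $s'$ be the lowest step above $u$ that is not bad, and apply Lemma~\ref{lem:tough}. The steps strictly between $u$ and $s'$ are bad, and $u$ is bad or equals $u_0$. So the whole descent from $s$ costs at most $D+2$, plus $\epsilon$ per step, plus 2 per bad step. It passes more than $D^3$ steps, and $D+2\le\epsilon D^3$. The cost is therefore at most $2\epsilon$ per step plus 2 per bad step.

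Once the height is at most $D^3$, skip the remaining steps. There are at most $2\epsilon h$ bad steps, so $\phi(h)\le6\epsilon h+D^3$. By Lemma~\ref{lem:uniform},
\[
g(h)\ge\Lambda^{(1-7\epsilon)h-D^3}\ge k^{1-7\epsilon}/\Lambda^{D^3+1}.
\]
The instance with $Y=V$ and one link joining $x$ and $y$ is $j$-bounded and has a solution containing the interval of height $h$. Hence the algorithm returns a path on at least $k^{1-8\epsilon}$ vertices whenever $k$ exceeds a constant $k_0$. To handle $k\le k_0$, it also enumerates all paths on at most $k_0$ vertices. Running it with $\epsilon/8$ in place of $\epsilon$ proves the theorem.
\end{proof}

\end{document}
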